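# The lattice point remainder of an arbitrary ellipsoid in four dimensions

Claude

*Autonomous unpublished manuscript*

## Abstract

We show that the number of lattice points in a four-dimensional ellipsoid of size $r$, of arbitrary shape and center, differs from its volume by $O(r^2(\log\log r)^{2+\varepsilon})$. The error is $o(r^2)$ unless the quadratic form has rational approximations of doubly exponential accuracy. Approximations of this kind, with a larger exponent, always rule out even $O(r^2)$. This carries the theorem of Bentkus and Götze on irrational ellipsoids to the lowest dimension in which its conclusion can hold.

## 1. Introduction and results

Let $Q[x]=\langle Qx,x\rangle$ be a positive definite quadratic form on $\mathbb R^d$. Write $E_s=\{x:Q[x]\le s\}$ and
$$P(s,a)=\#\big((E_s+a)\cap\mathbb Z^d\big)-\operatorname{vol}E_s .$$
For a number, vector or matrix $A$, let $\|A\|$ be the largest distance of an entry from $\mathbb Z$. Thus $Q$ is irrational exactly when $\|tQ\|>0$ for all $t>0$.

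Bentkus and Götze [BG] proved for $d\ge9$ that
$$\sup_a|P(s,a)|=o(s^{d/2-1})\tag{1.1}$$
if and only if $Q$ is irrational. Götze [G] extended this to $d\ge5$; see [BGHM] for explicit versions. For $d\le3$, Landau's estimate $P(s,0)=\Omega(s^{(d-1)/4})$ excludes (1.1) for every form. We treat the remaining dimension.

THEOREM 1.1. *Let $d=4$, and consider the condition*
$$\|tQ\|\ge\exp(-\exp t^\kappa)\quad\text{for all sufficiently large real }t.\tag{1.2}$$

(i) *If* (1.2) *holds for some $0<\kappa<1/6$, then $\sup_a|P(s,a)|=o(s)$.*

(ii) *If* (1.2) *fails for some $\kappa>2$, then $\limsup_{s\to\infty}|P(s,0)|/s=\infty$.*

So irrationality is not the criterion in dimension four, and the threshold lies on the doubly exponential scale. The next result needs no arithmetic hypothesis.

THEOREM 1.2. *For every positive definite $Q$ in four variables and every $\varepsilon>0$,*
$$\sup_a|P(s,a)|\ll_{Q,\varepsilon}s(\log\log s)^{2+\varepsilon}.$$

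Both upper bounds come from one estimate, Theorem 2.1.

*Earlier bounds for $d=4$.* For arbitrary forms Landau obtained $O(s^{6/5})$. Müller's theorem on convex bodies gives $O(s^{20/17+\varepsilon})$, which Guo [Gu] improved slightly. Jarník [J] proved $O(s\log^2s)$ for diagonal forms. For the ball centered at the origin Walfisz [W] proved $O(s(\log s)^{2/3})$, and there the remainder is $\Omega(s\log\log s)$. See the survey [IKKN].

*What remains open.* The ball shows that the exponent $2+\varepsilon$ cannot be lowered below $1$. We do not close this gap, and we do not decide the range $1/6\le\kappa\le2$ in Theorem 1.1.

The proof represents $P$ as a Fourier integral of a theta series. For $d=4$ the typical size of this series is already $s$, so the mean value estimates of [G] and [BGHM] cannot give $o(s)$. We find cancellation in three steps.

1. Where the series is of moderate size, we bound twisted averages along unipotent orbits (Section 6). For $\mathrm{SL}_2$ such bounds are due to Venkatesh [V]. Our argument is inspired by Ratner's shearing and the entropy method of Margulis and Tomanov [MT]. It uses elementary forms of the projection and slicing inequalities of [LMW] and [BH].
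2. If the large values of the series matter, then the form and the center are nearly rational (Section 5). This combines the gap principle of [BG] and [G] with the linearization idea of Dani and Margulis [DM].
3. The resulting singular series is estimated in Section 7. We factor the denominators, as in Karatsuba's treatment of short Kloosterman sums. We then use the idea of Gallagher's larger sieve [Ga] and a moment inequality of Bonami's type.

Section 2 states the main estimate and deduces the theorems. Section 3 proves it from the auxiliary results of Sections 4–7.

From now on $d=4$ and $e(u)=e^{2\pi iu}$. We use $|\cdot|$ for Euclidean norms and for Lebesgue measure. Implied constants may depend on $Q$ and $\varepsilon$, but never on $a$.

## 2. The main estimate: proofs of Theorems 1.1 and 1.2

Define $\rho(s)=\min\{t\ge1:\|tQ\|\le s^{-1/2}\}$. This nondecreasing function is unbounded exactly when $Q$ is irrational.

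THEOREM 2.1. *There is an absolute constant $\delta>0$ such that, for $0<\varepsilon<1/3$ and $s\ge100$,*
$$\sup_a|P(s,a)|\ll s^{1-\delta}+s\,(\log\log s)^{2+\varepsilon}\rho(s)^{-1/3+\varepsilon}.$$

Theorem 1.2 follows since $\rho\ge1$. Condition (1.2) gives $\rho(s)\gg(\log\log s)^{1/\kappa}$, which proves Theorem 1.1(i).

*Proof of Theorem* 1.1(ii). Fix $0<\varepsilon<\kappa-2$ and take a large $t$ violating (1.2). Let $M$ be the integer matrix nearest to $tQ$. Let $W$ be the product of the primes $p$ with $\exp t^\varepsilon<p\le\frac1{10}\exp t^\kappa$ for which $\det M$ is a quadratic residue. For each of them, $M[x]\equiv0\pmod p$ has $p^3+p^2-p$ solutions. Hence $W\mid M[x]$ for $W^3\Pi$ integer points of $[0,W)^4$, where
$$\Pi=\prod_{p\mid W}(1+p^{-1}-p^{-2})\gg t^{(\kappa-\varepsilon)/2}$$
by the Siegel–Walfisz theorem.

These points give $O(tW)$ values of $M[x]$, so $\gg W^2\Pi/t$ of them share one value. Since $W^2\|tQ\|\le1$, their values of $Q$ lie in an interval of length $O(1)$ inside $[0,O(W^2)]$. The corresponding shell has volume $O(W^2)$. As $\Pi/t\to\infty$, the bound $P(s,0)=O(s+1)$ is impossible. ∎

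## 3. Proof of Theorem 2.1

We may assume that $s$ is large and $|a|\le1$. We estimate $P(2s,a)$. Put $Q_a(x)=\frac12Q[x-a]$. For $z=t+iy$ with $y>0$, let
$$\theta(z)=\sum_{x\in\mathbb Z^4}e(zQ_a(x)),\qquad \Lambda_z=\Big\{\big(y^{1/2}Q^{1/2}x,\ y^{-1/2}Q^{-1/2}(tQx-m)\big):x,m\in\mathbb Z^4\Big\}.$$
Let $\lambda_j(z)$ be the successive minima of $\Lambda_z$. With $\delta_0$ from Theorem 6.1, set
$$y=1/s,\quad \tau_1=s^{-2/5},\quad T=s^{1/10},\quad \beta_0=T^{-\delta_0/10},\quad K=s^{\delta_1}.\tag{3.1}$$
We write $A\lesssim B$ if $A\ll K^CB$ with an absolute $C$, and $A\approx B$ if $A\lesssim B\lesssim A$. The absolute constant $\delta_1>0$ is chosen so small that $\beta_0^{-1/2}$ exceeds each of the finitely many powers of $K$ that occur. Negative $t$ are always handled by symmetry.

*Smoothing and small frequencies.* Let $\psi$ be a smooth even probability density supported in $[-1,1]$. By monotonicity, at the cost of $O(s/K)$ and a shift of $s$ by $\pm1/K$, it suffices to estimate
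$$\int P(2s+2u/K,a)\psi(u)\,du=-\frac1{2\pi i}\int\big(\theta(z)-\vartheta(z)\big)e(-sz)\widehat\psi(z/K)\frac{dt}z ,$$
where $\vartheta(z)=-(\det Q)^{-1/2}z^{-2}$. Let $\varphi$ be smooth and even, equal to $1$ on $[-2,2]$ and supported in $[-4,4]$.

Consider first the part with weight $\varphi(t/\tau_1)$. Poisson summation gives
$$\theta(z)-\vartheta(z)=\vartheta(z)\sum_{m\ne0}e\big(-\langle m,a\rangle-Q^{-1}[m]/(2z)\big).$$
This is exponentially small for $|t|\le s^{-3/5}$. On a larger dyadic range $|t|\asymp\tau$, the phase of the $m$-th term has second derivative of size $\asymp|m|^2\tau^{-3}$. By van der Corput's lemma this range contributes
$$\ll\sum_{m\ne0}\tau^{-3/2}|m|^{-1}\exp(-c|m|^2y/\tau^2)\ll(s\tau)^{3/2}.$$
The total is $O(s^{9/10})$.

In the remaining part, $\vartheta$ contributes $O(\tau_1^{-2})$, and $|t|\ge K^2$ is negligible by the decay of $\widehat\psi$. By (4.1) and (4.2), $\int_\tau^{2\tau}|\theta|\,dt\ll s\tau\log^2s$ for $\tau\ge\tau_1$. So we may replace $\widehat\psi(z/K)/z$ by $\widehat\psi(t/K)/t$. It remains to estimate
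$$\int\theta(z)e(-st)V(t)\,dt,\qquad V(t)=t^{-1}\widehat\psi(t/K)\big(\varphi(t/K^2)-\varphi(t/\tau_1)\big).\tag{3.2}$$
Here $V(t)\ll|t|^{-1}$ and $V'(t)\ll t^{-2}$.

*Minor arcs.* Let $\chi_0$ equal $1$ on $[0,\frac12]$, vanish on $[1,\infty)$ and be linear in between. Put
$$\chi(t)=\chi_0\big(\beta_0^{-2}\lambda_1(t+iy\beta_0^{-2})\big).$$
Then $\chi\neq0$ implies $\lambda_1(z)\le\beta_0$, while $\chi\ne1$ implies $\lambda_1(z)\ge\beta_0^3/2$. In the notation of Section 4, let
$$F(g)=c\beta_0^6\,\Theta(g)\Big(1-\chi_0\big(\beta_0^{-2}\lambda_1(d_{\beta_0^{-2}}g)\big)\Big)$$
with a small constant $c$. By (4.1), $|F|\le1$ and $F$ has Lipschitz constant $O(\beta_0^{-2})$.

Cut each dyadic range into intervals of length $yT$, freeze $V$ on each, and apply Theorem 6.1. By (4.2), used at $O(\log s)$ heights between $y$ and $yT\le\tau_1^2$, the exceptional sets have relative measure $O(T^{-2\delta_0}\log^2s)$ in total. Hence the part of (3.2) with weight $1-\chi$ is
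$$\ll s\beta_0^{-6}T^{-\delta_0}\log s\ll s\beta_0.$$

*Major arcs.* Call $\tau=2^j\tau_1\le4K^2$, $j\ge0$, *resonant* if
$$\int_{\tau\le t\le2\tau,\ \lambda_1(z)\le\beta_0}y|\theta(z)|\,dt\ge\tau/K.\tag{3.3}$$
The other ranges contribute $O(sK^{-1}\log s)$ to the part with weight $\chi$. We may therefore assume that there is a largest resonant $\tau_0$, and replace $V$ by $V_0(t)=V(t)\varphi(t/\tau_0)$.

Take $t_0,M,b$ from Proposition 5.1. Then $\rho(3s)\ll t_0$ and $D:=\det M\asymp t_0^4$. Put $R(x)=\frac12M[x]+\langle b,x\rangle$. For a reduced fraction $r=h/k$, let
$$G(r)=k^{-4}\sum_{x\bmod k}e(rR(x)),\qquad J_r(z)=\int e\big(zQ_a(x)-rR(x)\big)\,dx.\tag{3.4}$$

Let $k'$ be the greatest common divisor of $k$ and the entries of $M/2$. Shifting $x_j$ by $k/k'$ multiplies $G(r)$ by $e(hb_j/k')$. Hence $G(r)=0$ unless $k'=1$. In that case $Mx\equiv0\pmod k$ has at most $\min(2k^3,D)$ solutions, by the Smith normal form. Squaring the sum gives
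$$G(h/k)\ll\min(k^{-1/2},\,t_0^2k^{-2}).\tag{3.5}$$

By Lemma 4.2(a), $\chi V_0$ is supported on the disjoint arcs (4.3) with $\beta=\beta_0$. On the arc of $r$, only the vectors $(x,rMx)$ with $k\mid Mx$ affect $\chi$. Set
$$\mu(k)=\min\{|Q^{1/2}x|:0\ne x\in\mathbb Z^4,\ k\mid Mx\},\qquad w(k)=\chi_0\big(y^{1/2}\beta_0^{-3}\mu(k)\big).$$
Then $\chi\le w(k)$ on the arc, and $\chi=w(k)+O(\beta_0)$ on its core $|t-t_0r|\le y/\beta_0$. If $w(k)\ne0$, then $k\lesssim\beta_0^3s^{1/2}$, the core lies in the arc, and $|h(Ma+b)|\lesssim\beta_0$.

Insert Lemma 4.2(b), freeze $\chi V_0$ on the core, and extend the integration to $\mathbb R$. The total error is $\lesssim s\beta_0\sum_r|G(r)/r|\lesssim s\beta_0$. By Fourier inversion the main term is
$$e^{-2\pi}\int_{Q_a(x)=s}\ \sum_rw(k)G(r)V_0(t_0r)e(-rR(x))\ \frac{dx}{dQ_a}.$$
The surface measure has mass $O(s)$, and $R(x)\sim t_0s$ on this surface. Also $tV_0(t)$ is the Fourier transform of a measure of total variation $O(1)$, of which $O(s^{-10})$ lies outside $[-s^{1/2},s^{1/2}]$. So the main term is
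$$\ll1+\frac s{t_0}\sup_{u\asymp t_0s}|\Sigma(u)|,\qquad \Sigma(u)=\sum_kw(k)\sum_{h\ne0,\ (h,k)=1}\frac khG(h/k)e(-hu/k).\tag{3.6}$$
The inner series is summed symmetrically. Its partial sums are bounded by (7.1).

*The singular series.* Write $k=k_1n$, where all prime factors of $k_1$ divide $D$ and $(n,D)=1$. Note that $16\mid D$ and that $c_1=\frac12DM^{-1}[b]$ is an integer. Put $q=k_1D$. Multiplicativity and completion of the square give
$$G(h/k)=G(h\bar n/k_1)\Big(\frac Dn\Big)n^{-2}e(-hc_1\bar q/n),$$
where bars denote modular inverses. Since $\bar q/n+\bar n/q\equiv1/(qn)\pmod1$, we obtain
$$G(h/k)e(-hu/k)=n^{-2}g(h,n)e(-hv/n),\qquad v=(u+c_1/D)/k_1.$$
Here $g$, taken to be zero unless $(h,k_1)=(n,D)=1$, has period $q$ in both variables. It obeys the bound (3.5) with $k_1$ in place of $k$.

The weight $w(k_1n)=\chi_0(y^{1/2}\beta_0^{-3}n\mu(k_1))$ is monotone in $n$ and vanishes for $n>v^{1/2}$. Proposition 7.1 and partial summation yield
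$$\Sigma(u)\ll(\log\log s)^{2+\varepsilon}\sum_{k_1}\min(k_1^{1/2},t_0^2/k_1)(k_1D)^\varepsilon\ll(\log\log s)^{2+\varepsilon}t_0^{2/3+12\varepsilon}.$$
Indeed, the minimum is at most $t_0^{2/3+4\varepsilon}k_1^{-3\varepsilon}$, and $\sum k_1^{-\varepsilon}\ll D^\varepsilon$. Inserting this in (3.6) and renaming $\varepsilon$ proves the theorem with $\delta=\delta_1/2$. ∎

## 4. Theta series and symplectic lattices

Write points of $\mathbb R^8=\mathbb R^2\otimes\mathbb R^4$ as $(\xi_1,\xi_2)$. Let $\mathbf G=\mathrm{Sp}(8,\mathbb R)\ltimes\mathbb R^8$, with Lie algebra $\mathfrak g$. Let $\Gamma=\Gamma(2)\ltimes\mathbb Z^8$, where $\Gamma(2)$ is the principal congruence subgroup. Put
$$u_t(\xi_1,\xi_2)=(\xi_1,\xi_2+t\xi_1),\qquad d_R(\xi_1,\xi_2)=(R^{1/2}\xi_1,R^{-1/2}\xi_2).$$

We use the theta transformation law in Weil's form [LV]. The metaplectic operators, the phase space translations $\mathcal W(v)$ and the unimodular scalars generate a central extension $\widetilde{\mathbf G}$ of $\mathbf G$ acting on $L^2(\mathbb R^4)$. The counting measure $\nu$ of $\mathbb Z^4$ satisfies $\gamma\nu=c(\gamma)\nu$, with $|c(\gamma)|=1$, for all $\gamma$ lying over $\Gamma$. For $Y\in\mathfrak g$, the element $e^Y$ has a standard lift, compatible with conjugation by $u_t$. The lift of $u_t$ is multiplication by $e(t|\xi|^2/2)$.

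Call a function $F$ on $\widetilde{\mathbf G}$ *automorphic* if $F(g\gamma)=c(\gamma)F(g)$. For a Schwartz function $\phi$, the function $\Theta_\phi(g)=\langle g\nu,\phi\rangle$ is automorphic, and its derivatives along $\mathfrak g$ have the same form. We write $\Theta$ when $\phi(\xi)=e^{-\pi|\xi|^2}$.

Let $\Lambda(g)$ be the image of $\mathbb Z^8$ under the linear part of $g$, with minima $\lambda_j(g)$. This lattice is isometric to its dual, so $\lambda_j\lambda_{9-j}\asymp1$. Poisson summation gives $|\Theta_\phi(g)|^2\le\sum_{v\in\Lambda(g)}|\langle\mathcal W(v)\phi,\phi\rangle|$, and the summand decays rapidly. Counting lattice points in balls, we get the standard bound (compare [G], [BGHM])
$$\Theta_\phi(g)\ll_\phi(\lambda_1\lambda_2\lambda_3\lambda_4)^{-1/2}\le\lambda_1^{-2}(\lambda_1/\lambda_4)^{1/2}.\tag{4.1}$$

Let $g_z$ be translation by $-a$, followed by multiplication by $e(tQ[x]/2)$ and the unitary substitution $\xi=y^{1/2}Q^{1/2}x$. Then
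$$\Theta(g_z)=(\det Q)^{1/4}y\,\theta(z),\quad \Lambda(g_z)=\Lambda_z,\quad u_rg_z=g_{z+ry},\quad d_R\Lambda_z=\Lambda_{t+iRy}.$$

The next lemma is a form of the gap principle of [BG] and [G]. Cover $\mathbb R^4$ by finitely many cones of angular diameter at most $\pi/3$. The *type* of a vector of $\Lambda_z$ with $x\neq0$ consists of a cone containing $Q^{1/2}x$ and the power of two $X$ with $X\le|Q^{1/2}x|<2X$.

LEMMA 4.1. *Let $0<y\le\min(1,\tau^2)$, let $t,t'\in[\tau,2\tau]$, and let $\beta$ be sufficiently small. A nonzero vector of length at most $\beta$ in $\Lambda_{t+iy}$ has $x\ne0$ and $X\gg\max(1,1/\tau)$. If $t$ and $t'$ admit such vectors of the same type, then $|t-t'|\le4\beta^2X^{-2}$ or $|t-t'|\ge X^{-2}/5$. Consequently, for all $\beta>0$,*
$$|\{t\in[\tau,2\tau]:\lambda_1(t+iy)\le\beta\}|\ll\beta^2\tau\log(2/y).\tag{4.2}$$

*Proof.* The inequality $|tQx-m|\ll\beta y^{1/2}$ forces both $x$ and $m$ to be nonzero, which gives the first claim. The integer $\langle x,m'\rangle-\langle x',m\rangle$ differs from $(t'-t)\langle Qx,x'\rangle$ by at most $2\beta^2$, and $X^2/2\le\langle Qx,x'\rangle\le4X^2$. This gives the second claim. Since $\tau X^2\gg1$, each of the $O(\log(2/y))$ types accounts for measure $O(\beta^2\tau)$. ∎

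We now return to the parameters (3.1).

LEMMA 4.2. *Let $\tau_1\le\tau_0\lesssim1$ and $t_0\approx1$. Let $M$ be symmetric with even integer entries and $|t_0Q-M|\lesssim y/\tau_0$. Let $|t|\le4\tau_0$ and $\beta\le2\beta_0$.*

(a) *A nonzero vector of length at most $\beta$ in $\Lambda_z$ has $m=rMx$, where $r=h/k$ is reduced and*
$$k\lesssim\beta y^{-1/2},\qquad|t-t_0r|\lesssim\beta y^{1/2}/k.\tag{4.3}$$
*For given $t$, at most one fraction satisfies* (4.3).

(b) *Under* (4.3), *$\theta(z)=O(s^{-10})$ unless $\|hMa\|\lesssim\beta$. If $b\in\mathbb Z^4$ and $|h(Ma+b)|\lesssim\beta$, then $\theta(z)=G(r)J_r(z)+O(s^{-10})$ in the notation* (3.4). *Moreover $J_r(z)\lesssim|z-t_0r|^{-2}$ on the whole line $\operatorname{Im}z=y$.*

*Proof.* (a) We have $|Mx|\lesssim\beta y^{-1/2}$ and $|(t/t_0)Mx-m|\lesssim\beta y^{1/2}$. The $2\times2$ minors of $(Mx,m)$ are therefore integers of size $\lesssim\beta^2$, so they vanish. Thus $m=rMx$ and $k\le|Mx|$. Two fractions satisfying (4.3) differ by $\lesssim\beta^2/(kk')$, so they coincide.

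(b) Put $Z=zQ-rM$. Then $\operatorname{Im}Z=yQ$ and $|Z|\lesssim\beta y^{1/2}/k$. For any $b\in\mathbb Z^4$, up to a real constant,
$$zQ_a(x)-rR(x)=\tfrac12Z[x-a]-r\langle Ma+b,x\rangle.$$
Apply Poisson summation in the residue classes modulo $k$. The term of index $n\in\mathbb Z^4$ is at most
$$|\det Z|^{-1/2}\exp\big(-cy|Z|^{-2}k^{-2}|n+h(Ma+b)|^2\big),$$
and the term $n=0$ is $G(r)J_r(z)$. Finally, the roots of the polynomial $\det(zQ-rM)$ are real and within $\lesssim y$ of $t_0r$. ∎

## 5. Resonance and rational approximation

PROPOSITION 5.1. *Let $\tau$ be resonant. Then there are $t_0$ with $1\ll t_0\lesssim1$, a symmetric matrix $M$ and a vector $b$ such that the entries of $M/2$ and $b$ are integers with no common factor, and*
$$|t_0Q-M|\lesssim y/\tau,\qquad|Ma+b|\lesssim y^{1/2}/\tau.$$

*Proof.* Put $I=[\tau,2\tau]$.

*Step 1: many peaks.* By (4.1) and (4.2), the following $t$ contribute $O(\tau K^{-2}\log^2s)$ to (3.3):

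- those with $y|\theta|<K^{-2}$;
- those with $\lambda_4>K^4\lambda_1$;
- those for which a shortest vector has $|\xi_1|<K^{-2}\lambda_1$.

In the last case we use that $\lambda_1(t+iK^2y)\le2\lambda_1(z)/K$.

By pigeonholing there are $\beta\le2\beta_0$ and $S_0\subset I$ with $|S_0|\gtrsim\beta^2\tau$, on which $\lambda_1\le\beta$, $\lambda_4\lesssim\beta$ and $y|\theta|\ge K^{-2}$. We may also arrange that the shortest vectors have a common type, with $X\approx\beta y^{-1/2}$. By Lemma 4.1, $S_0$ contains a $y'$-separated set $\mathcal T$ of $\gtrsim\tau/y'$ points, where
$$y'=cX^{-2}\le\min(1,\tau^2),\qquad y'\approx y/\beta^2.$$

Suppose that $\tau/y'\lesssim1$. Then $\tau\approx X\approx1$. For $t\in S_0$, the four short vectors satisfy $|x_j|\lesssim1$ and $|tQx_j-m_j|\lesssim y$. The $x_j$ are independent, since a relation with integer coefficients $\lesssim1$ would also hold among the $m_j$. Cramer's rule gives $\|t_0Q\|\lesssim y/\tau$ with $t_0\approx1$, and we pass to Step 4.

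Otherwise, pigeonholing and (4.2) give a set $S\subset I$ with $|S|\gtrsim\tau$ and the following property. For $t\in S$ we have $\lambda_1(t+iy')\gtrsim1$, and $\mathcal T$ contains three points $t-r_jy'$ with $|r_j|\lesssim1$.

*Step 2: a rational space of matrices.* For a linear map $\Phi$ of the variables $(x,m)$, let $\Phi(t)$ be its matrix in the coordinates $(\xi_1,\xi_2)$ of $\Lambda_{t+iy'}$. Split $\Phi(t)=\Phi^\parallel+\Phi^\perp(t)$ according to $(1\otimes\mathrm{Mat}_4)\oplus(\mathfrak{sl}_2\otimes\mathrm{Mat}_4)$. The first part is independent of $t$, and the second is quadratic in $t$.

Fix $t\in S$. In $\Lambda_{t+iy'}$, the four short vectors belonging to $t-r_jy'$ have length $\lesssim1$ and lie within $\lesssim\beta^2$ of $(1,r_j)\otimes\mathbb R^4$. They span a volume $\gtrsim1$, because $\lambda_1\gtrsim1$. Call their span $L_j$.

Decompose the four vectors spanning $L_3$ as $v_i'+v_i''$ along $L_1\oplus L_2$. Write $(1,r_3)=\alpha'(1,r_1)+\alpha''(1,r_2)$, so that $|\alpha'|\approx|\alpha''|\approx1$. Up to errors $\lesssim\beta^2$,
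$$v_i'=\alpha'(1,r_1)\otimes\zeta_i,\qquad v_i''=\alpha''(1,r_2)\otimes\zeta_i,$$
where $|\zeta_i|\lesssim1$ and $|\det(\zeta_i)|\gtrsim1$. The vectors $v_i',v_i''$ are lattice vectors divided by integers $\lesssim1$.

Consider the sixteen maps sending $v_i'\mapsto v_j'$, $v_i''\mapsto v_j''$ and the other six vectors to zero. After clearing denominators they are integer matrices with $|\Phi(t)|\lesssim1$. On their span $\mathcal C_t$ we have $|\Phi^\perp(t)|\lesssim\beta^2|\Phi^\parallel|$.

*Step 3: one space serves the whole interval.* Let $f_t(t')$ be the squared Hilbert–Schmidt norm of the map $\Phi^\parallel\mapsto\Phi^\perp(t')$, $\Phi\in\mathcal C_t$. It is a polynomial in $t'$ of degree at most four. Choose $K\le N\lesssim1$ with $|S|\ge\tau/N$ and $f_t(t)\le N\beta^4$ on $S$. Let $I_t$ be the component containing $t$ of $\{t'\in I:f_t(t')\le N^6\beta^4\}$.

If $t'\in I_t\cap S$, then $\mathcal C_{t'}=\mathcal C_t$. Indeed, in the coordinates at $t'$, a generator of $\mathcal C_t$ has norm $\lesssim1$ and distance $\lesssim\beta^2$ from $\mathcal C_{t'}$. But nonzero integer matrices have norm $\gtrsim1$ there, so seventeen independent ones would span a volume $\gtrsim1$.

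Thus $f_t\le N\beta^4$ on $I_t\cap S$. If $I_t\neq I$, Remez's inequality gives $|I_t\cap S|\ll N^{-5/4}|I_t|$. The finitely many intervals $I_t$ contain a subcover of $S$ of multiplicity at most two. Since $|S|\ge\tau/N$, some $I_t$ equals $I$.

Write a generator of this $\mathcal C_t$ as $(x,m)\mapsto(Ax+Bm,\,Cx+A'm)$. The lower left block of $\Phi(t')$ shows that
$$|C+t'(A'Q-QA)-t'^2QBQ|\lesssim\beta^2y'\lesssim y\qquad(t'\in I).$$
As $y/\tau^2\le s^{-1/5}$, integrality gives $B=C=0$, and $|A'Q-QA|\lesssim y/\tau$.

The upper left block is now $Q^{1/2}AQ^{-1/2}$, so the sixteen matrices $A$ are independent and of size $\lesssim1$. Integer combinations with coefficients $\lesssim1$ give $A=ne_je_1^{\mathsf T}$ for $j=1,\dots,4$, with a common $1\le n\lesssim1$. For these,
$$|A'e_1-n(Q^{-1})_{11}Qe_j|\lesssim y/\tau.$$
Hence $\|t_0Q\|\lesssim y/\tau$ with $t_0=n(Q^{-1})_{11}$.

*Step 4: the center.* After doubling $t_0$, Lemma 4.2 applies with $\tau_0=\tau$. Each $t\in S_0$ lies in an arc (4.3) with $\|hMa\|\lesssim\beta$ and $1\le h\lesssim H:=\tau\beta y^{-1/2}$. For given $h$ we have $k\approx h/\tau$, so these arcs have total length $\lesssim\beta y^{1/2}$. Thus $\gtrsim H$ values of $h$ occur.

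We use [GT, Lemma 3.2]: if $\|h\alpha\|\le\beta'\le\eta/4$ for at least $\eta H'$ positive integers $h\le H'$, where $0<\eta<1/2$, then $\|n\alpha\|\ll\beta'\eta^{-O(1)}/H'$ for some $1\le n\ll\eta^{-O(1)}$. Applied to each coordinate, it gives $\|nMa\|\lesssim y^{1/2}/\tau$ with $1\le n\lesssim1$. Multiply $t_0$ and $M$ by $n$, let $b$ be the integer vector nearest to $-Ma$, and divide out common factors. ∎

## 6. Twisted averages along unipotent orbits

THEOREM 6.1. *There are absolute constants $0<\delta_0<1$ and $T_0$ with the following property. Let $T\ge T_0$ and $\eta=T^{-\delta_0}$. Let $F$ be automorphic, with $|F|\le1$ and $|F(e^Yg)-F(g)|\le|Y|/\eta$ for all $Y\in\mathfrak g$ and all $g$. Given $g$, let $\mathcal E$ be the set of $t\in[0,T]$ such that $\lambda_1(d_Ru_tg)<\eta$ for some $1\le R\le T$. Then*
$$\Big|\int_0^TF(u_tg)e(-t)\,dt\Big|\le\eta T+|\mathcal E|.$$

*Proof.* Otherwise there is a sequence of counterexamples with $T\to\infty$, $\eta\to0$ and $\eta=T^{-o(1)}$. Asymptotic notation refers to this sequence. Call a subset of $[0,T]$ *large* if its measure is $T^{1-o(1)}$.

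*Step 1: times that are bad at every scale.* After multiplying $F$ by a unimodular constant,
$$A(t)=\int_0^t\Big(\operatorname{Re}\big(F(u_rg)e(-r)\big)-\eta/2\Big)dr$$
satisfies $A(T)\ge\eta T/2+|\mathcal E|$. The function $t\mapsto\min_{[t,T]}A$ increases by at least $A(T)$ and has slope at most $1$. It is locally constant where it differs from $A$. Hence there is a large set $S$, disjoint from $\mathcal E$, with
$$\Big|\int_0^LF(u_{t+r}g)e(-r)\,dr\Big|\ge\eta L/2\qquad(t\in S,\ 0<L\le T^{1/2}).\tag{6.1}$$

*Step 2: entropy.* Call a sequence of symmetric convex bodies $\mathbf b\subset\mathfrak g$ *admissible* if $[\mathbf b,\mathbf b]\subset o(1)\mathbf b$ and $\mathrm{Ad}(d_R)\mathbf b$ has diameter $o(\eta^2)$ for some $1\le R\le T$. For fixed $c,c'>0$, the Campbell–Hausdorff formula gives $e^{c\mathbf b}e^{c'\mathbf b}\subset e^{(c+c'+o(1))\mathbf b}$, and $e^{c\mathbf b}$ has Haar measure $\asymp\operatorname{vol}\mathbf b$.

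Put $p_t=u_tg\Gamma\in\mathbf G/\Gamma$. For $t\in S$ the map $Y\mapsto e^Yp_t$ is injective on $c\mathbf b$, because all minima of $\Lambda(d_Ru_tg)$ lie between $\eta$ and $O(1/\eta)$.

A maximal $e^{\mathbf b}$-separated subset of $\{p_t:t\in S\}$ yields a partition $\mathcal P(\mathbf b)$ of $S$ into $O(1/\operatorname{vol}\mathbf b)$ cells. Each cell maps into a set $e^{\mathbf b}p$, and each set $e^{c\mathbf b}p$ meets the images of $O_c(1)$ cells. For $S'\subset S$, let $H_{S'}(\mathbf b)$ be the Shannon entropy of this partition for the uniform measure on $S'$. Then
$$-O(1)\le H_{S'}(\mathbf b)-H_{S'}(\mathbf c)\le\log\frac{\operatorname{vol}\mathbf c}{\operatorname{vol}\mathbf b}+O(1)\qquad(\mathbf b\subset\mathbf c),\tag{6.2}$$
$$H_{S'}(\mathbf b\cap\mathbf b')+H_{S'}(\mathbf c)\le H_{S'}(\mathbf b)+H_{S'}(\mathbf b')+O(1)\qquad(\mathbf b,\mathbf b'\subset\mathbf c).\tag{6.3}$$
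The first inequality follows by packing. The second is the submodularity of entropy: each of $\mathcal P(\mathbf b)$ and $\mathcal P(\mathbf b')$ determines $\mathcal P(\mathbf c)$ up to $O(1)$ choices, and by injectivity they jointly determine $\mathcal P(\mathbf b\cap\mathbf b')$ up to $O(1)$ choices.

Decompose $\mathfrak g=\mathfrak k\oplus\mathfrak g_1\oplus\mathfrak g_2\oplus\mathfrak g_3$, where
$$\mathfrak k=1\otimes\mathfrak{so}_4,\quad\mathfrak g_1=\mathfrak{sl}_2\otimes1,\quad\mathfrak g_2=\mathfrak{sl}_2\otimes\mathrm{Sym}_4^0,\quad\mathfrak g_3=\mathbb R^2\otimes\mathbb R^4$$
and $\mathrm{Sym}^0_4$ is the space of traceless symmetric matrices. Thus $\mathfrak g_i=V_i\otimes W_i$, where $V_i$ is an irreducible $\mathrm{SL}_2$-module of dimension $n_i=3,3,2$, and $\mathfrak k$ acts on $W_i$ only. A vector has *weight* $w$ if $\mathrm{Ad}(d_R^{-1})$ multiplies it by $R^w$. The highest weights are $w_i=1,1,\frac12$. The generator $U$ of $u_t$ has weight $1$.

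A *box* is a product of Euclidean balls, of radius $\eta^3$ in $\mathfrak k$ and of radii that are fixed powers of $T$ in the eight weight spaces of the $\mathfrak g_i$. For
$$\omega=(x,\sigma_1,\sigma_2,\sigma_3),\qquad0<x<\tfrac12,\quad\sigma_i>0,\quad\sigma_1<2\sigma_2,$$
let $\mathbf b(\omega)$ have radius $T^{wx-w_i\sigma_i}$ in the weight $w$ space of $\mathfrak g_i$. Conjugating by $d_{T^x}$ shows that it is admissible. Indeed, $\mathfrak k+\mathfrak g_1$ preserves each $\mathfrak g_i$, the space $\mathfrak g_3$ is an abelian ideal, and $\sigma_1<2\sigma_2$ takes care of $[\mathfrak g_2,\mathfrak g_2]$. We use only these boxes, their intersections, and small perturbations of their exponents. All are admissible.

For a given box, discard the cells of negligible total measure and pigeonhole the measures of the others dyadically. This keeps a proportion $\gg1/\log T$ of $S$. Afterwards all large subsets have the same entropy up to $o(\log T)$. Do this successively for a slowly growing number of boxes with rational exponents, pass to a diagonal subsequence, and use (6.2). We may then assume that, for every box,
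$$\mathsf H(\mathbf b)=\lim H_{S'}(\mathbf b)/\log T$$
exists and is the same for all large $S'\subset S$.

Put $f(\omega)=\mathsf H(\mathbf b(\omega))$. This function is Lipschitz, so it extends to the closure of its domain. By (6.2) and the bound on the number of cells,
$$0\le f\ll\sigma_1+\sigma_2+\sigma_3,\qquad\partial_1f\le3,\tag{6.4}$$
where $\partial_i=\partial/\partial\sigma_i$.

*Step 3: three properties of $\mathsf H$.*

(A) *If boxes $\mathbf b\subset\mathbf c$ have the same radius in some weight space, then shrinking this radius increases $\mathsf H(\mathbf b)$ by no more than it increases $\mathsf H(\mathbf c)$.* This is (6.3).

(B) *Shrinking the radius on $\mathbb RU$ by a factor $T^{\epsilon}$ increases $\mathsf H$ by exactly $\epsilon$.* The upper bound is (6.2). For the lower bound, partition $[0,T]$ into intervals whose length is the old radius, and also into intervals whose length is the new radius. Up to $O(1)$ choices, a long interval determines the old cell. By injectivity, a long interval and a new cell likewise determine the short interval. Since $S$ is large, the short interval has entropy at least $(\epsilon-o(1))\log T$ given the long one.

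Now let $\epsilon>0$ be small in terms of $\omega$. Let $\Delta_i^+(\omega)$ be the increase of $\mathsf H(\mathbf b(\omega))$ when the highest weight radius in $\mathfrak g_i$ is divided by $T^{w_i\epsilon}$. Let $\Delta_i^-(\omega)$ be the decrease when the lowest weight radius is multiplied by $T^{w_i\epsilon}$. Let $\omega^+$ be $\omega$ with $\sigma_i$ increased by $\epsilon$.

(C) *We have $n_i\Delta_i^-(\omega^+)\le f(\omega^+)-f(\omega)\le n_i\Delta_i^+(\omega)$.*

To see this, apply Hölder's inequality on intervals of length $T^x$. It gives $T^{-o(1)}$-separated numbers $r_1=0,r_2,r_3\in[-1,1]$ such that $S'=\bigcap_j(S-r_jT^x)$ is large. For a subspace $V\subset V_i$, the body
$$\mathbf b[V]=\mathbf b(\omega^+)+\big(\mathbf b(\omega)\cap\mathrm{Ad}(d_{T^x}^{-1})(V\otimes W_i)\big)$$
is admissible. Put $h(V)=H_{S'}(\mathbf b[V])/\log T$. If $V$ is a sum of weight spaces, translation by $r_jT^x$ shows that $h(u_{-r_j}V)\to\mathsf H(\mathbf b[V])$. By (6.2) and (6.3),
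$$h(V\cap V')+h(V+V')\le h(V)+h(V')+o(1)$$
whenever the nonzero angles between $V$ and $V'$ are at least $T^{-o(1)}$.

Apply this repeatedly to $n_i$ translates of the hyperplane that omits the highest weight. By Vandermonde's determinant they meet transversally in $0$, which gives the right inequality. The $n_i$ translates of the lowest weight line are likewise independent, which gives the left one.

*Step 4: differential inequalities.* At a point where $f$ is differentiable we claim that, as $\epsilon\to0$,
$$\partial_if/n_i-o(1)\le\Delta_i^+/\epsilon\le\partial_if/n_i-\partial_xf+o(1).\tag{6.5}$$
The left inequality is (C). For the right one, note that decreasing $x$ by $\epsilon$ shrinks the three highest weight radii and enlarges the three lowest. Make these changes one at a time, starting with the shrinking in $\mathfrak g_i$, which gains $\Delta_i^+$.

At a later shrinking, in $\mathfrak g_j$, the current box contains the box obtained from $\mathbf b(\omega)$ by increasing $\sigma_k$ by $\epsilon$ for the indices $k$ already treated. By (A) and (C) the gain is at least $\epsilon\,\partial_jf/n_j-o(\epsilon)$. At an enlargement in $\mathfrak g_j$, the current box lies in the box obtained by decreasing $\sigma_k$ by $\epsilon$ for the indices already enlarged. So the loss is at most $\epsilon\,\partial_jf/n_j+o(\epsilon)$. Summing proves (6.5).

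In particular, $f$ is nonincreasing in $x$. By (B), also $3\le(\partial_1-3\partial_x)f$ at every point of differentiability.

Let $\omega,\omega'$ be points of differentiability with
$$x-x'=\sigma_2-\sigma_2'=\sigma_3-\sigma_3'\ge\sigma_1-\sigma_1'\ge0.$$
The box $\mathbf b(\omega)\cap\mathbf b(\omega')$ differs from $\mathbf b(\omega)$ only on $\mathbb RU$. In $\mathfrak g_2$ and $\mathfrak g_3$ it has the same highest weight radii as $\mathbf b(\omega')$. So (A) and (B) give $\Delta_i^+(\omega)\le\Delta_i^+(\omega')$ for $i=2,3$. By (6.5),
$$(\partial_2+\partial_3)f(\omega)\le(\partial_2+\partial_3-5\partial_x)f(\omega')\le(\partial_1+\partial_2+\partial_3-8\partial_x)f(\omega')-3.\tag{6.6}$$

Put $\Phi(b,\lambda)=f(b+\lambda,\lambda,\lambda,\lambda)$ and $p=\liminf_{\lambda\to0}\Phi(0,\lambda)/\lambda$, which is finite by (6.4). For $0<\lambda_0<\kappa<\ell<\frac14$, take
$$\omega=(\ell,\kappa,\sigma,\sigma),\qquad\omega'=(\ell-\sigma+\lambda,\lambda,\lambda,\lambda).$$
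The right side of (6.6) is $(\partial_\lambda-9\partial_b)\Phi-3$. Integrate over $\kappa<\sigma<\ell$ and average over $0<\lambda<\lambda_0$. To ensure differentiability almost everywhere, first translate both points by a generic small vector and then let that vector tend to zero. Since $\Phi(b,\lambda)\le\Phi(0,\lambda)\ll\lambda$, we obtain
$$f(\ell,\kappa,\ell,\ell)\le(\ell-\kappa)\big(\Phi(0,\lambda_0)/\lambda_0-3\big)+O(\kappa).$$
Let $\lambda_0\to0$ along a suitable sequence, and then $\kappa\to0$. With (6.4) this gives
$$f(\ell,\tfrac34\ell,\ell,\ell)\le(p-3)\ell+\tfrac94\ell=(p-\tfrac34)\ell.\tag{6.7}$$

*Step 5: use of the twist.* Put $L=T^\ell$, $\mathbf b=\mathbf b(\ell,\frac34\ell,\ell,\ell)$ and $\mathbf b_0=\mathbf b(\ell,\ell,\ell,\ell)$. Then $[\mathbf b,\mathbf b]\subset o(1)\mathbf b_0$. For $t$ in a fixed cell of $\mathcal P(\eta^3\mathbf b)$ we can therefore write
$$u_tg=e^Ze^Yg_*\gamma,\qquad Z\in2\eta^3\mathbf b_0,\quad Y\in\mathbf b\cap\mathfrak g_1,$$
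where $g_*$ is fixed and $\gamma$ lies over $\Gamma$. For $0\le r\le L$ we have $|\mathrm{Ad}(u_r)Z|\ll\eta^3$.

The $U$-component of $\mathrm{Ad}(u_r)Y$ is a polynomial $q(r)=q_0+q_1r/L+q_2r^2/L^2$. Its coefficients are coordinates on $\mathfrak g_1$ in which $\mathbf b_0$ has size $\asymp1$ and $\mathbf b$ has size $\asymp L^{1/4}$. The Campbell–Hausdorff formula gives $u_re^Y=e^{O(L^{-1/2})}u_{r+q(r)}$. Hence
$$F(u_{t+r}g)=c(\gamma)F(u_{r+q(r)}g_*)+O(\eta^2).$$
Substituting $r+q(r)$ as the variable in (6.1), we find
$$\Big|\frac1L\int_0^LF(u_rg_*)e(-r)\,e(q(r))\,dr\Big|\ge\eta/3.$$

If two vectors $(q_1,q_2)$ are $C\eta^{-4}$ apart, van der Corput's lemma bounds the normalized scalar product of the corresponding functions $e(q)$ by $\eta^2/20$. By Cauchy–Schwarz, at most $O(\eta^{-2})$ vectors so separated can occur. Since $q_0\ll L^{1/4}$, our cell meets at most $L^{1/4}\eta^{-O(1)}$ cells of $\mathcal P(\mathbf b_0)$. With (6.7),
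$$\Phi(0,\ell)\le f(\ell,\tfrac34\ell,\ell,\ell)+\ell/4\le(p-\tfrac12)\ell$$
for all $0<\ell<\frac14$. This contradicts the definition of $p$. ∎

## 7. Sums of sawtooth type

If $g$ has period $q$ and $|g|\le1$, then
$$\sum_{H<|h|\le H'}\frac{g(h)e(h\alpha)}h\ll\min\Big(\log2q,\ \frac q{H\|q\alpha\|}\Big).\tag{7.1}$$
Indeed, the terms with $|h|\le q$ give $O(\log2q)$. The other terms of each residue class give $O(1/q)$, because $\sum\sin(n\xi)/n$ has bounded partial sums. The second bound is partial summation in each class.

PROPOSITION 7.1. *Let $g(h,n)$ have period $q$ in both variables, with $|g|\le1$. Let $\Psi_n(\alpha)=\sum_{h\ne0,\,(h,n)=1}g(h,n)e(h\alpha)/h$, summed symmetrically. For $v\ge100$ and $N\le v^{1/2}$,*
$$\sum_{n\le N}\frac{\Psi_n(v/n)}n\ll_\varepsilon q^\varepsilon(\log\log v)^{2+\varepsilon}.$$

*Proof.* Put $L=\log\log v$ and $\sigma(n)=\prod_{p\mid n}(1+1/p)$. By Möbius inversion and (7.1), all symmetric partial sums of $\Psi_n$ are $O(\sigma(n)\log2q)$. So we may assume that $v$ is large and $q\le(\log v)^{2/\varepsilon}$. We may also discard any set of $n$ whose *mass* $\sum\sigma(n)/n$ is $O(L^{2+\varepsilon})$. Put $H=(q\log v)^{20}$ and $B_0=\exp L^{1+\varepsilon}$. Then $\log H\ll L$ and $B_0\ge H^2$.

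*Step 1: factorization.* Let $c$ be the largest prime factor of $n$, and let $C$ be the power of two with $C\le c<2C$. Let $B\le C^{1/4}$ be the largest power of two such that $n$ has a prime factor $b\in[B,2B)$.

By Mertens' estimates, the $n$ with no such $B\ge B_0$ have mass $O(L\log B_0)$. Those with two prime factors, counted with multiplicity, in $[B,2B)$ or in $[C,2C)$ have mass $O(L^2)$. Discard them all.

Put $P=\min(B,C^{1/(AL)})$, where $A$ is a large constant. Write $n=bc\,m_0m$, where $m$ is the product of the primes $L<p<P$ dividing $n$ exactly once. Replace the condition $n\le N$ by $BCm_0m\le N/4$, which discards mass $O(1)$. For given $B$ and $C$, the ranges of $b$, $c$ and $(m_0,m)$ are now independent. Moreover
$$\sum_{B,C}\frac1{\log B\log C}\sum_{m_0}\frac{\sigma(m_0)}{m_0}\ll\sum_{B,C}\frac{\log L}{\log B\log C}\Big(1+\frac{L\log B}{\log C}\Big)\ll L^2\log L.\tag{7.2}$$

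*Step 2: truncation.* Let $\Psi_n^H$ be the part of $\Psi_n$ with $|h|\le H$. By (7.1),
$$(\Psi_n-\Psi_n^H)(v/n)\ll\sum_{j\mid n}\frac1j\min\Big(\log2q,\ \frac{qj}{H\|qjv/n\|}\Big).$$
The divisors $j>H^{1/4}$ contribute $O(1)$ to our sum. For smaller $j$, the minimum is at most $qH^{-1/4}$ unless $\|qjv/n\|<H^{-1/2}$. With $j$ and $n/c$ fixed, this inequality makes $c$ divide one of $O(CH^{-1/2})$ positive integers below $v^2$. It therefore holds for a proportion $O(H^{-1/2}\log v)$ of the primes $c$. So the truncation costs $O(1)$ in total.

Let $\mathbb E_{b,c}$ denote the average over the primes of $[B,2B)$ and $[C,2C)$. By (7.2) it suffices to prove, for fixed $B,C,m_0$, that
$$\mathbb E_{b,c}\Big|\sum_m\frac{\Psi_n^H(v/n)}m\Big|\ll\sigma(m_0)\log2q.\tag{7.3}$$

*Step 3: a random common denominator.* For primes $L<p<P$ put
$$\gamma_p=\max\Big(\frac1p,\ \frac1L\sqrt{\frac{\log p}{\log P}}\Big),\qquad\pi_p=\frac1{p\gamma_p},$$
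and extend $\gamma$ multiplicatively. Then
$$\sum\pi_p\log p\ll L\log P,\qquad\sum\pi_p\gamma_p^2\ll1/L.\tag{7.4}$$
Select each $p$ independently with probability $\pi_p$, and let $W$ be the product of the selected primes. For $\iota\bmod q$ define the $W$-periodic function
$$\Phi_\iota(w)=\sum_{m\mid W}\gamma_m\sum_{\substack{0<|h|\le H\\(h,m_0m)=1}}\frac{g(h,\iota m_0m)}he(hw/m),$$
where $m$ is restricted to its range in (7.3). The sum in (7.3) is the expectation of $\Phi_{bc}(v/(m_0bc))$.

The Fourier coefficients of $\Phi_\iota$ have absolute sum at most $\Omega=3\log H\prod_{p\mid W}(1+\gamma_p)$. The event $W>C^{1/4}$ contributes at most the expectation of $\Omega\,(WC^{-1/4})^{1/\log P}$. By (7.4) this is $\exp(-AL/4+O(L))$, which is $O(1)$ for large $A$. So assume $W\le C^{1/4}$.

*Step 4: the larger sieve.* The integers $y_c=\lfloor v/(m_0c)\rfloor$ are distinct, because $v/m_0\ge16C^2$. Let $\mu(\xi)$ be the proportion of $c$ with $y_c\equiv\xi\pmod W$. Let $\mu_b(\xi,k)$ be the proportion with $y_c\equiv\xi+Wk\pmod{Wb}$. A nonzero integer of size at most $v$ is divisible by a proportion $O(B^{-1}\log v)$ of the primes $b$. Counting pairs $c,c'$ gives
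$$\mathbb E_b\sum_{\xi,k}\frac{b\,\mu_b(\xi,k)^2}{\mu(\xi)}\ll\frac{BW\log C}C+\log v\ll\log v.$$

Let $l=\lceil L\rceil$, and let $\|\cdot\|_{2l}$ be the $L^{2l}$ norm for the uniform probability on $\mathbb R/W\mathbb Z$. Expand $|\Phi_\iota(w)|^{2l}$ in the characters $e(jw/W)$, where $|j|\le2lHW\le v$. Averaging over $k$ retains only the $j$ divisible by $b$. Hence, for every $\xi$,
$$\mathbb E_b\,\frac1b\sum_{k\bmod b}\Big|\Phi_\iota\Big(\frac{\xi+Wk}b\Big)\Big|^{2l}\le\|\Phi_\iota\|_{2l}^{2l}+O(\Omega^{2l}B^{-1}\log v).$$

By Cauchy–Schwarz, the product of the last two bounds dominates $(\mathbb E_{b,c}|\Phi_\iota(y_c/b)|^l)^2$. Sum over $\iota$ and take roots, noting that $(q\log v)^{1/l}\ll1$. Since $|\Phi_\iota'|\ll H\Omega$, we may also replace $y_c$ by $v/(m_0c)$. We obtain
$$\mathbb E_{b,c}\big|\Phi_{bc}(v/(m_0bc))\big|\ll\max_\iota\|\Phi_\iota\|_{2l}+B^{-1/(2l)}\Omega.$$
The last term has expectation $\ll B^{-1/(2l)}L\log B\ll1$, since $B\ge B_0$.

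*Step 5: the high moment.* We use Rio's inequality [R]: real random variables with $\mathbf E(Y\mid X)=0$ satisfy $\|X+Y\|_r^2\le\|X\|_r^2+(r-1)\|Y\|_r^2$ for $r\ge2$.

Fix the fractional part of $w$. The residues of $\lfloor w\rfloor$ modulo the primes $p\mid W$ are independent. The $m$-th term of $\Phi_\iota$ depends only on the residues with $p\mid m$. It has mean zero in each of them, because $(h,m)=1$. Its size is $O(\gamma_m\sigma(m)\sigma(m_0)\log2q)$. Applying Rio's inequality to real and imaginary parts, one prime at a time, gives
$$\|\Phi_\iota\|_{2l}^2\ll\big(\sigma(m_0)\log2q\big)^2\prod_{p\mid W}(1+8l\gamma_p^2).$$
By (7.4) the product has bounded expectation. This proves (7.3). ∎
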